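\documentclass[onecolumn,amsmath,amssymb]{revtex4}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}
\begin{document}
\title{Essential singularity in the velocity of a front with a weak columnar defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how strongly a weak columnar defect changes the velocity of a growing front, for the growth model equivalent to the totally asymmetric simple exclusion process (TASEP). If one bond has hopping rate $1-\varepsilon$, we prove that the maximal current satisfies $e^{-C/\varepsilon}\le \frac14-j_\varepsilon\le e^{-c/\varepsilon}$ for small $\varepsilon$. This is the order conjectured by Janowsky and Lebowitz and by Costin, Lebowitz, Speer and Troiani. The change was previously known to be positive and smaller than every power of $\varepsilon$. We also show that the effect of the defect stays far below the intrinsic fluctuations of the front up to times $e^{c/\varepsilon}$.
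\end{abstract}
\maketitle

\section{Introduction}

Driven interfaces can respond to a local perturbation in a nonlocal way. If a one-dimensional front of the Kardar-Parisi-Zhang (KPZ) class \cite{KPZ} is driven harder along a single column, it may develop facets and move faster as a whole. In the mean-field theory of Wolf and Tang \cite{WT} this happens for any excess driving, and the velocity change is quadratic in the excess. Myllys {\it et al.} \cite{MYL} observed such facets in slow combustion of paper. Their velocity change seemed, however, to vanish at a nonzero excess.

The standard lattice version of the problem is the TASEP in which one bond has rate $1-\varepsilon$ and all others have rate 1 \cite{JL}. The slow bond plays the role of the advancing defect, and the maximal current $j_\varepsilon$ that of the front velocity, with $j_0=1/4$. A nonzero threshold was proposed for a related model in Ref.~\cite{KM}, and TASEP simulations gave $\varepsilon_c\approx0.2$ \cite{MYL,HTN}; see Ref.~\cite{SOH} for a later numerical study. Series expansions suggested instead that $\frac14-j_\varepsilon$ behaves as $e^{-{\rm const}/\varepsilon}$ \cite{JL,CLST}. Nonrigorous renormalization arguments for directed polymers lead to the same form, the defect being marginally relevant \cite{RG}.

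Basu, Sidoravicius and Sly \cite{BSS} proved that $j_\varepsilon<1/4$ for all $\varepsilon>0$, without an explicit bound. Sarkar, Sly and Zhang \cite{SSZ} proved that $\frac14-j_\varepsilon=O(\varepsilon^p)$ for every $p$. They noted that the method of Ref.~\cite{BSS} could at best give a lower bound $e^{-C/\varepsilon^2}$, and left the order $e^{-c/\varepsilon}$ open. Here we prove that order from both sides.

Two ideas come from these works: gains from nearly optimal detours accumulate over scales \cite{BSS}, and they can be bounded inductively by controlling near ties \cite{SSZ}. We measure the gain in a box with stationary boundary data, where it is additive up to a term of exactly second order in the effective defect strength. The constants lost in passing to this box then do not accumulate from scale to scale.

\section{Model details}

Give the sites $v\in\mathbb Z^2$ independent exponential weights $\xi_v$ of mean 1. Paths take steps $e_1$ and $e_2$. The passage time $T(u,v)$ is the largest weight of a path from $u$ to $v$, ends included, and a maximizing path is a geodesic. The site $(i,t)$ has {\it row} $t$ and {\it offset} $i-t$, and $\bar a=(a,a)$. To {\it reinforce} an integer interval $I$ is to multiply $\xi_{\bar a}$, $a\in I$, by $1+\theta=1/(1-\varepsilon)$. The resulting passage time is $T^I$. It is known \cite{SEP1,BSS} that
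\begin{equation}
\frac1{j_\varepsilon}=4+\Xi,\qquad \Xi=\lim_{n\to\infty}\frac1n\E T^{[1,n]}(\bar1,\bar n)-4 .
\end{equation}

\begin{theorem}
There are $c,C,\varepsilon_0>0$ such that $e^{-C/\varepsilon}\le\Xi\le e^{-c/\varepsilon}$ for $0<\varepsilon\le\varepsilon_0$. The same holds, with other constants, for $\frac14-j_\varepsilon$.
\end{theorem}

Below, $c$ and $C$ are positive constants independent of $\theta$ and of all lengths. We write $w_n=\lceil n^{2/3}\rceil$ and $\osc_J=\max_J-\min_J$. A variable $U$ has an {\it exponential tail on scale} $x$ if $\P(U>mx)\le Ce^{-cm}$. We use the Harris inequality \cite{HAR} and the following known facts about the model without a defect.

(F1) For $\alpha>1$ there is a Busemann function $F^\alpha$, defined up to a constant, whose increments depend on the weights to their southwest. It obeys $F^\alpha(v)=\xi_v+\max_iF^\alpha(v-e_i)$. Along any down-right path its increments are independent exponentials, of mean $\alpha$ horizontally and $\alpha/(\alpha-1)$ vertically. The {\it dual weights} $\check\xi_v=\min_iF^\alpha(v+e_i)-F^\alpha(v)$ strictly southwest of that path are independent exponentials of mean 1, independent of these increments \cite{BCS,SEP2}. We write $F$ for the case $\alpha=2$, and $B$ for its counterpart under rotation by $180^\circ$.

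(F2) For $\alpha'>\alpha$, the increments of $F^{\alpha'}$ on a row to the left of a given site are independent of those of $F^\alpha$ to its right \cite{FS,BBS}.

(F3) For $1/2\le m/n\le2$, the absolute deviation of the passage time of an $m\times n$ rectangle from $(\sqrt m+\sqrt n)^2$ has an exponential tail on scale $n^{1/3}$ \cite{LR}. So has $F^\alpha(\bar n)-F^\alpha(\bar0)-4n$ for $|\alpha-2|\le n^{-1/3}/2$ \cite{EJS}.

(F4) The backward geodesics of $F$ from adjacent sites of a row stay disjoint for $\ell$ rows with probability at most $C\ell^{-2/3}$ (Ref.~\cite{COAL}, Theorem 2).

(F5) Given $M,\eta>0$, there is $M^*$ such that the following hold with probability at least $1-\eta$ for large $n$, with $w=w_n$. (a) All geodesics between diagonal sites of a given interval of length $n$ stay at offsets of modulus at most $M^*w$. (b) For all $u,v$ on two given rows $n$ apart, at offsets $|y|,|y'|\le Mw$, we have $|T(u,v)-4n-2(y'-y)|\le M^*\sqrt w$. (c) For these $u,v$, the increment $T(u,v+e_1)-T(u,v)$ lies between the corresponding increments of $F^{2\pm M^*/\sqrt w}$. For (a) and (b) see Refs.~\cite{BSS,BGZ}. Item (c) is the path-crossing comparison with the exit-point bound \cite{BCS,CP}.

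Now consider the box $[-L,L+N+1]\times[1,N]$. A {\it crossing path} enters it from a site $p$ just south or west of it, and leaves to a site $q$ just north or east of it. Its value is $F(p)+B(q)$ plus its weight in the box. Let $Z^I$ be the largest value when $I\subset[1,N]$ is reinforced. Let $\gamma$ be the optimal path for $Z=Z^\emptyset$, and put
\[ G(I)=Z^I-Z. \]

The {\it cut} $t$ consists of the edges entering the box from the west above row $t$, its edges from row $t$ to row $t+1$, and the edges leaving it to the east in rows $\le t$. Each crossing path uses exactly one of them. We label the middle edges by the offset of their lower end, and continue the labeling along the side edges. The best unreinforced value through the edge $(p,q)$ with label $y$ is $S_t(y)=F(p)+B(q)$. On the middle edges
\[
S_t=f_t+b_t,\qquad f_t(y)=F(t+y,t)-2y,\qquad b_t(y)=B(t+y,t+1)+2y .
\]
By (F1), $S_t$ is a random walk along the whole cut, each step being the difference of two independent exponentials of mean 2. For $s\le t$, the increments of $F$ along cut $s$, the box weights in rows $(s,t]$ (the {\it slab}), and the increments of $B$ along cut $t$ are independent. For $s<t$ we put
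\[
\tilde T(y,y')=T\big((s+y,s+1),(t+y',t)\big)-2(y'-y)-4(t-s),
\]
so that $f_t(y')=4(t-s)+\max_y[f_s(y)+\tilde T(y,y')]$. Every statement about the rows below a cut has a rotated counterpart for the rows above it.

The {\it deficit} of a path from $u$ to $v$ is $F(v)-F(u)$ minus the sum of its unreinforced weights, $u$ excluded. Its {\it dual deficit} is $F(v)-F(u)$ minus the sum of its dual weights, $v$ excluded. Both are nonnegative.

We always take $L$ large after fixing $N$ and $\theta$. A long path in the box collects weight about 1 per column, as there are only polynomially many such paths, while $F$ grows by about 2 per column. Hence, except with probability exponentially small in $L$, no path spanning $L/8$ columns has deficit or dual deficit below $2N+2\theta\sum_{a=1}^N\xi_{\bar a}$. The exception contributes $o(1/L)$ to our expectations and is neglected. In particular, paths of small deficit that come near the diagonal stay at offsets $|y|\le L/4$.

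\section{Results}

We first define an effective defect strength $g_k$ at length $3^k$. We then bound its growth from above and from below.

\subsection{Effective defect strength}

Let
\[ X(I)=\max_{a\le b\in I}\,[T^I(\bar a,\bar b)-T(\bar a,\bar b)] . \]
Reinforcing $I$ raises any passage time by at most $X(I)$, whatever is reinforced outside $I$. To see this, replace the new geodesic, between its first and last diagonal sites in $I$, by an old one. Thus $X$ is subadditive and $G(I)\le X(I)$. Also, $X(I)$ increases with $I$ and depends only on the rows in $I$.

Let $F^I$ be obtained from the values of $F$ on row 0 with $I$ reinforced. Since $0\le F^I-F\le X(I)$, we have:

\smallskip\noindent
$(*)$ A portion of an $F^I$-optimal path with no reinforced site after its initial site has deficit at most $X(I)$.
\smallskip

Let $q_k$ be the smallest $q$ with $\P(X([1,3^k])>q3^{k/3})\le1/2$, and put
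\[
g_k=\max(\theta,q_0,\dots,q_k),\qquad \varphi_k=\min_{I\subset[1,N],\,|I|=3^k}\frac{L}{3^k}\,\E G(I).
\]
The $g_k$ do not depend on the box. For bounded $k$ we have $g_k\le C\theta$, since $X(I)\le\theta\sum_{a\in I}\xi_{\bar a}$.

\begin{lemma}\label{tail}
If $|I|\le3^{k+1}$, then $\P(X(I)>mg_k|I|^{1/3})\le Ce^{-c\sqrt m}$ for $m\ge0$.
\end{lemma}

\pf We use a restarting argument of Khas'minskii type. By subadditivity we may take $|I|=n=3^i$ with $i\le k$. Put $d=g_kn^{1/3}$. Scan the rows, and start a new interval as soon as the $X$ of the current one exceeds $d$. By independence of the rows, the number $\nu$ of completed intervals satisfies $\P(\nu\ge p)\le2^{-p}$. Subadditivity gives $X(I)\le(\nu+1)(d+\theta\max_I\xi_{\bar a})$. Finally, $\P(\theta\max_I\xi_{\bar a}>\sqrt m\,d)\le ne^{-\sqrt m\,n^{1/3}}$.\epf

\subsection{Environment of the optimal path}

The path $\gamma$ passes through a given window of width $w$ with probability of order $w/L$. We need to know that this rare event does not favor other rare events. We begin with standard random-walk bounds.

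\begin{lemma}\label{walk}
Let $S$ have the steps of $S_t$, with $S(0)=0$, and let $\zeta_i=S(iw)/\sqrt w$. Uniformly in the integers $w,\nu\ge1$ and in $h\ge1$:

(a) $\P(\max_{i\le\nu}\zeta_i\le h)\le Ch\nu^{-1/2}$;

(b) $\P(\max_{i\le\nu}\zeta_i\le1,\ \zeta_\nu\ge-h)\le Ch^2\nu^{-3/2}$;

(c) $\P(\zeta_i\le hi^{1/10}\text{ for all }i\le\nu)\le Ch^2\nu^{-1/2}$.
\end{lemma}

\pf By the Sparre Andersen theorem \cite{FEL}, $\zeta$ stays nonpositive for $\nu$ steps with probability of order $\nu^{-1/2}$. By the Harris inequality, it stays nonpositive for $\lceil h^2\rceil$ steps and ends below $-h$ with probability at least $c/h$. Following such a piece by a walk of maximum at most $h$ gives a nonpositive walk. This proves (a).

For (b), apply (a) to the first third of the walk and to the reversed last third. The sum over the middle third has density at most $C\nu^{-1/2}$ and must fall in an interval of length $h+1$.

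For (c), split the walk at the time $i$ of its maximum, and apply (b) to the reversed first part. This gives $C\sum_ih^2(1+i)^{-13/10}(\nu-i+1)^{-1/2}$.\epf

For an interval $J$ that meets $[-L/4,L/4]$, let
\[ \cN_t(J,h)=\{\max_JS_t\ge\max_{|z|\le L}S_t(z)-h\}. \]
We define $\cN$ in the same way for any walk $S=f_s+b_t$ with $s\le t$. To {\it sharpen} a profile at $J$ is to increase its increments to the left of $J$ and to decrease those to the right. Consider an event determined by the increments of $f_s,b_t$ and by variables independent of them. We call it {\it tame for} $J$ if its indicator does not increase under sharpening. An event that depends only on increments inside $J$ is tame.

\begin{lemma}\label{dec}
(i) If $E$ is tame for $J$, then $\P(E\cap\cN(J,h))\le C\,\P(E)^{0.99}(h^2+|J|)/L$.

(ii) If $E$ depends only on the weights in rows $(t-n,t]$, $w=w_n$, $|J|\le18w$ and $h\ge1$, then
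\[ \P(E\cap\cN_t(J,h\sqrt w))\le Ch^4\,\P(E)^{1/2}\,w/L . \]
\end{lemma}

\pf (i) The claim is trivial for $|J|\ge L/4$. Otherwise, condition on everything except the increments outside $J$. Sharpening favors $\cN$, so the two events are negatively correlated. By Lemma \ref{walk}(a) on both sides, the conditional probability of $\cN$ is at most $C(1+h+\osc_JS)^2/L$. H\"older's inequality gives the claim.

(ii) Put $S'=f_{t-n}+b_t$ and $U=\max_JS_t-\min_JS'-4n$. For any $y\in J$,
\[ U\le f_t(y)-f_{t-n}(y)-4n+\osc_JS_t+\osc_JS'. \]
So $U$ has an exponential tail on scale $\sqrt w$ by (F3). The formula for $f_t$ in terms of $\tilde T$ shows that $\{U\ge x\}$ is tame for $J$ with respect to $S'$.

Let $z_i$ run over the points at distance $iw$ from $J$, $i\ge1$, on both sides. Put
\[ V=\max\Big\{1,\ \frac U{\sqrt w},\ \sup_{z_i}\frac{-\tilde T(z_i,z_i)}{i^{1/10}\sqrt w}\Big\}. \]
Then $E\cap\{V\ge m\}$ is tame and has probability at most $C\P(E)^{1/2}e^{-cm}$. We have $S_t(z)\ge S'(z)+4n+\tilde T(z,z)$. Hence $\cN_t(J,h\sqrt w)\cap\{V<m+1\}$ implies, for $|z_i|\le L$, that $S'(z_i)$ exceeds the value of $S'$ at the nearer end of $J$ by at most $(h+2m+2)i^{1/10}\sqrt w$. This last event is favored by sharpening and depends only on increments outside $J$. By Lemma \ref{walk}(c) its probability is at most $C(h+m)^4w/L$. Apply the Harris inequality and sum over the integer part $m$ of $V$.\epf

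For an interval of length $\ell$, let $\Lambda$ be the largest of $0$ and $4(b-a+1)-T(\bar a,\bar b)$ over its subintervals $[a,b]$. Each subinterval is a disjoint union of dyadic intervals, at most two of each length. Superadditivity, (F3) and a union bound therefore show that $\Lambda$ has an exponential tail on scale $\ell^{1/3}$.

\begin{lemma}\label{loc}
Let $w=w_\ell$ and $K\ge1$. With probability at least $1-Ce^{-cK}$, all $a\in(t-\ell,t]$ and $|y|\ge Kw$ satisfy
\[ T(\bar a,(t+y,t))-2y-T(\bar a,\bar t)\le-c|y|/\sqrt w . \]
\end{lemma}

\pf Follow a path from $o=(t-\ell,t-\ell)$ through $\bar a$ to $(t+y,t)$. This bounds the left side, for any $\alpha$, by
\[ [F^\alpha(\bar t)-F^\alpha(o)-4\ell]+2\Lambda+[F^\alpha(t+y,t)-F^\alpha(\bar t)-2y]. \]
Take $\alpha=2\mp1/(2\sqrt w)$ for $\pm y>0$. The first two terms have exponential tails on scale $\sqrt w$. The last is a random walk in $|y|$ with drift $-1/(2\sqrt w)$. It stays below $-|y|/(4\sqrt w)$ for all $|y|\ge Kw$, except with probability $Ce^{-cK}$.\epf

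The next lemma extends the duality between coalescence and dual geodesics \cite{PIM} to nearly optimal paths. Let $\cD(J,\ell,h)$ be the event that some path from row $t-\ell$, ending on its first arrival at row $t$ at an offset in $J$, has dual deficit at most $h$.

\begin{lemma}\label{dual}
(i) Suppose two paths from row $t-\ell$ to offsets $y<y'$ on row $t$ are disjoint in rows $(t-\ell,t]$ and have total deficit at most $h$. Then $\cD([y,y'],\ell,h)$ occurs.

(ii) The event $\cD(J,\ell,h)$ is tame for $J$ with respect to $S_t$. If $w=w_\ell$, $1\le r\le2w$, $|J|\le9r$ and $m\ge1$, then $\P(\cD(J,\ell,m\sqrt r))\le Cm^2(r/w)^{0.95}$.
\end{lemma}

\pf (i) Draw an arrow from each $v$ to the one of $v-e_1,v-e_2$ with larger $F$, and a dual arrow from $v-e_1-e_2$ to the other one. Both deficits are sums of step costs. A step along the appropriate arrow costs nothing, and the alternative costs $|F(v-e_1)-F(v-e_2)|$. With dual sites drawn shifted by $(\frac12,\frac12)$, arrows and dual arrows never cross. This remains true if both are switched at some sites $v$.

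Switch them so that the two paths consist of arrows in rows $(t-\ell,t]$. Start between the paths on row $t-\ell$ and follow the dual arrows. The resulting path stays between them and arrives in $[y,y']$. It pays only at switched sites, at most once at each, and the same amount as the original paths paid there.

(ii) Let $\check T(u,z)$ be the dual passage time from $u$ to $(t+z,t-1)$. The least dual deficit of a path from $u$ arriving at $z$ is the amount by which $\check T(u,z)-F(t+z,t)$ falls short of its maximum over $z$. The dual weights are independent of $f_t$ and $b_t$. Sharpening lowers $F$ outside $J$ relative to $J$, which proves tameness.

Attach to each side of $J$ a flank of $r'=\lceil m^2r+\log^2w+C\rceil$ increments. Multiply the increments of $F$ by $1-r'^{-1/2}$ on the left flank and by $1+r'^{-1/2}$ on the right one. Except with probability $2e^{-cr'}\le C/w$, both flank sums exceed $r'$. Then $-F$ on $J$ is raised by more than $m\sqrt r$ relative to its values beyond the flanks. So $\cD(J,\ell,m\sqrt r)$ is mapped into $\cD(J',\ell,0)$, where $J'$ includes the flanks.

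A path of zero dual deficit separates the geodesics from two adjacent sites. Hence $\P(\cD(J',\ell,0))\le Cr'/w$ by (F4). The density of the modified law with respect to the original one has bounded $L^{100}$ norm. H\"older's inequality gives the bound $C(r'/w)^{0.99}\le Cm^2(r/w)^{0.95}$.\epf

\subsection{Interaction between parts of the defect}

Fix a cut $t$ and a length $n\le3^{k+1}$ with $g=g_k\le1$. Put
\[ X=X((t-n,t]),\quad d=gn^{1/3},\quad W=w_n,\quad \ell_0=\lceil\max(1,d^3)\rceil\le n . \]
Let $y_0$ be the label at which $\gamma$ crosses the cut. For $\ell_0\le\ell\le n$, call $y$ {\it reachable} if $|y|\le L/4$ and some path from a diagonal site in rows $(t-2\ell,t]$ to $(t+y,t)$ has deficit at most $X$. Let $E_\ell$ be the event that some reachable $y\ne y_0$ satisfies both of the following:
\begin{itemize}
\item $S_t(y)\ge S_t(y_0)-2X$;
\item either $|y-y_0|>4w_\ell$, or $\cD(J,\ell,2X)$ occurs for the interval $J$ with ends $y$ and $y_0$.
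\end{itemize}
Let $E_*$ be $E_{\ell_0}$ without the second requirement.

\begin{lemma}\label{tie}
(i) Let $G=G((t-n,t])$, and let the reinforced optimal path cross cut $t$ at $y$. For $m,K\ge0$,
\[ \P(G>0,\ X\ge md,\ |y|\ge KW)\le Ce^{-c\sqrt m-c\sqrt K}\,W/L . \]
In particular $\E G\le Cgn/L$ and $\E G^2\le Cd^2W/L$.

(ii) We have $\E[X;E_\ell]\le Cd^2w_\ell^{0.4}W^{0.1}/L$. The same holds for $E_*$ with $\ell=\ell_0$.
\end{lemma}

\pf Write $w=w_\ell$. Let $\max(1,d^2)\le r\le2w$, $|J|\le9r$, $K={\rm dist}(0,J)/w$, and
\[ Y=1+X/d+\osc_Jf_t/\sqrt r. \]
We first show that, for $h,m\ge1$,
\begin{equation}\label{rare}
\P\big(Y\ge m,\ J\text{ contains a reachable point},\ \cN_t(J,h\sqrt r)\big)\le Ch^4e^{-c\sqrt m-c\sqrt K}\,W/L .
\end{equation}
If $Y\ge m$, then $X\ge(m-1)d/2$ or $\osc_Jf_t\ge(m-1)\sqrt r/2$. If $y$ is reachable from $\bar a$, then
\[ f_t(y)-f_t(0)\le X+T(\bar a,(t+y,t))-2y-T(\bar a,\bar t). \]
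For $K\ge2$, it follows that the conclusion of Lemma \ref{loc} fails, or $X\ge cKd$, or $f_t$ oscillates by $cK\sqrt w$ on the convex hull of $J\cup\{0\}$. Apply Lemma \ref{dec}(i) to the oscillation events. Apply Lemma \ref{dec}(ii), with $2n$ rows, to the others. This gives one bound that decays in $m$ and one that decays in $K$. Their geometric mean is Eq.~(\ref{rare}).

(i) Take $\ell=n$ and $r=W$. If $G>0$, then $y$ is reachable by $(*)$, and $S_t(y)\ge\max S_t-X$. Sum Eq.~(\ref{rare}) over blocks $J$ and over the integer part of $Y$, with $h$ equal to that integer part.

(ii) Let $r_0$ and $r_1$ be the smallest powers of 2 that are at least $\max(1,d^2)$ and $w$, respectively. Assign to $y$ the largest power of 2, $r\in[r_0,r_1]$, with $2r-1\le|y-y_0|$. If there is none, assign $r_0$. Divide the offsets into blocks of $r$ sites. Let $J_1$ be the block of $y$, and let $J$ be $J_1$ extended by $4r$ sites on each side. If $r<r_1$, then $y_0\in J$ and $\cD(J,\ell,2X)$ occurs.

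Fix $r$ and $J_1$, and suppose that $m\le Y<m+1$ and $m'-1\le\osc_Jb_t/\sqrt r<m'$. Then $X\le md\le m\sqrt r$. Outside $J$, the walk $S_t$ exceeds its value at the nearer end of $J$ by at most $h\sqrt r$, where $h=3m+m'$. This last event involves only steps outside $J$, and it implies $\cN_t(J,h\sqrt r)$.

Suppose that $2r-1\le|y-y_0|$. Then $y_0$ lies beyond the $r$ steps adjacent to $J_1$ on one of its two sides. Let $\Sigma$ be the sum of the decrements of $B$ over these steps. It is independent of their ratios, of the other steps of the cut, and of the weights in rows $\le t$. Its density at $2r+x\sqrt r$ is at most $Cr^{-1/2}e^{-c|x|}$. Given the other variables, the near tie between the maxima over $J_1$ and beyond these steps confines $\Sigma$ to an interval of length $2md$.

Moreover, $\osc_Jb_t\le2|\Sigma-2r|+\Omega$, where $\Omega$ depends on the ratios and the other increments of $b_t$ in $J$, and has an exponential tail on scale $\sqrt r$. So, given the weights in rows $\le t$ and the steps outside $J$, the near tie and the value $m'$ together have probability at most
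\[ Cm\,d\,r^{-1/2}e^{-cm'}. \]
In the remaining case $|y-y_0|<2r_0-1$ we have $1<r_0<2d^2$, and the same bound holds without using the tie.

The contribution of $(r,J_1)$ to $\E[X;E_\ell]$ is therefore at most
\[ Cd^2r^{-1/2}\sum_{m,m'\ge1}m^2e^{-cm'}p_{mm'} . \]
Here $p_{mm'}$ is the probability in Eq.~(\ref{rare}), with $\cD(J,\ell,2m\sqrt r)$ also required if $r<r_1$. Lemmas \ref{dec}(i) and \ref{dual}(ii) give
\begin{equation}\label{rare2}
p_{mm'}\le Ch^4(r/w)^{0.9}\,r/L .
\end{equation}
If $r=r_1$, or if we are considering $E_*$, then $r\ge cw$, and Eq.~(\ref{rare2}) holds without $\cD$.

Now combine Eq.~(\ref{rare2}) to the power $0.9$ with Eq.~(\ref{rare}) to the power $0.1$. The sums over $m$ and $m'$ converge, and the sum over $J_1$ gives a factor $Cw/r$. The result is $Cd^2r^{0.21}w^{0.19}W^{0.1}/L$. Summing over $r$ proves (ii).\epf

\begin{prop}\label{inter}
Let $I,I'$ be adjacent intervals of length at most $n\le3^{k+1}$, and let $g_k\le1$. Then
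\[ \E[G(I\cup I')-G(I)-G(I')]\le Cg_k^2\,n/L . \]
\end{prop}

\pf Let $I$ end at row $t$. On cut $t$, let $H$ be the increase of $F$ caused by $I$, and $H'$ the increase of $B$ caused by $I'$. Let $y$ maximize $S_t+H+H'$. Put $\Delta=H(y)-H(y_0)$ and $\Delta'=H'(y)-H'(y_0)$. Testing $Z^I$ and $Z^{I'}$ at $y$ and $y_0$, in both orders, gives
\[ G(I\cup I')-G(I)-G(I')\le\min(\Delta,\Delta'). \]
Also, $S_t(y_0)-S_t(y)\le\Delta+\Delta'$. By rotation it suffices to treat the case $\Delta\ge\Delta'$, with $n=|I|$. Then $S_t(y)\ge S_t(y_0)-2X$.

Put $\ell_{-1}=0$ and $\ell_i=2^i\ell_0$. Let $F_i$ be $F$ with $I\cap(-\infty,t-\ell_i]$ reinforced. Then $H=\sum_{i\ge0}H_i$, where $H_i=F_{i-1}-F_i\in[0,X]$.

Suppose $H_i(y)>H_i(y_0)$ with $i\ge1$, and take $\ell=\ell_{i-1}$. The $F_{i-1}$-optimal path to $y$ uses a reinforced site in rows $(t-2\ell,t-\ell]$, so $y$ is reachable by $(*)$. This path cannot meet the $F_i$-optimal path to $y_0$ at a site $v$ in rows $(t-\ell,t]$. These rows are unreinforced for both, so a meeting would give $H_i(y)\le H_i(v)\le H_i(y_0)$. By $(*)$ and Lemma \ref{dual}(i), $E_\ell$ occurs. Similarly, $H_0(y)>H_0(y_0)$ implies $E_*$. Thus
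\[ \Delta\le X\mathbf 1_{E_*}+\sum_{i\ge0:\ \ell_i<n}X\mathbf 1_{E_{\ell_i}} . \]
By Lemma \ref{tie}(ii), the right side has mean at most $Cd^2W^{1/2}/L\le Cg_k^2n/L$.\epf

For a single site we may take $g=\theta$ in Lemma \ref{tie}(i), since $X(\{a\})=\theta\xi_{\bar a}$. Repeated division into thirds then gives, for $g_{k-1}\le1$,
\begin{equation}\label{up}
\varphi_k\le C(\theta+k\,g_{k-1}^2).
\end{equation}

\subsection{Comparison with arbitrary end points}

The variable $X$ is a maximum over end points, while $G$ refers to stationary boundary data. To compare them we splice two Busemann functions, a device due to Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}.

\begin{prop}\label{comp}
There is $k_*$ such that $q_k\le\frac12g_{k-1}+C\varphi_k$ whenever $k\ge k_*$ and $g_{k-1}\le1$.
\end{prop}

\pf Let $I$ attain $\varphi_k$, and put $n=3^k$ and $w=w_n$. Divide $I$ into $K_0$ equal blocks, with $K_0$ a power of 3. Given $a\le b$ in $I$, remove from $[a,b]$ the blocks of $a$ and $b$ and their inner neighbors. What remains is empty or a union of blocks $I'=(s,t]$.

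Reinforcing only $I'$ lowers $T^I(\bar a,\bar b)$ by at most four times the largest $X$ of a block. By Lemma \ref{tail}, this loss exceeds $g_{k-1}n^{1/3}/2$ with probability at most $CK_0\exp(-cK_0^{1/6})$. Fix $K_0$ so that this is at most $1/4$.

For a given $I'$, let $X'$ be the largest $T^{I'}(\bar a,\bar b)-T(\bar a,\bar b)$ over the pairs leading to $I'$. For small $\eta$ and large $n$ we construct an event $\mathcal G$ with
\begin{equation}\label{goal}
\P(\mathcal G^c)\le C\eta,\qquad \E[X';\mathcal G]\le C_\eta\,\frac Lw\,\E G(I').
\end{equation}
There are at most $K_0^2$ intervals $I'$, and $G(I')\le G(I)$. So Markov's inequality, with a small fixed $\eta$, will finish the proof.

{\it Step 1: crossing points.} At strength $\theta'\le\theta$ on $I'$, let $\omega_{\theta'}(y,y')$ be the sum of the $\xi_{\bar a}$ on the slab geodesic from $y$ to $y'$. It is the $\theta'$-derivative of the slab passage time. Call $(y,y')$ {\it used} if $\omega_{\theta'}(y,y')>0$ and the geodesic for one of our pairs $(a,b)$ crosses cuts $s$ and $t$ at $y$ and $y'$. Then
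\begin{equation}\label{int}
X'\le\int_0^\theta\sum_{(y,y')\ {\rm used}}\omega_{\theta'}(y,y')\,d\theta' .
\end{equation}
Likewise, $G(I')$ equals the integral of $\omega_{\theta'}$ at the crossing points of the optimal crossing path.

Before its first reinforced site and after its last one, a geodesic that contributes to Eq.~(\ref{int}) is an unreinforced geodesic between diagonal sites. By (F5a) we may include in $\mathcal G$ that all these portions stay at offsets of modulus at most $Mw$.

{\it Step 2: distant competitors.} For $|y|,|y'|\le Mw$, let ${\rm Far}(y,y')$ be the following event. Every crossing path with a label of modulus above $M'w$ on cut $s$ or $t$ has a value at strength $\theta$ below the best unreinforced value through $(y,y')$. We claim that, for large $M'$, all slabs outside a set of probability $2\eta$ satisfy
\begin{equation}\label{far}
\P({\rm Far}(y,y')\mid{\rm slab})\ge cw/L\qquad\text{for all }|y|,|y'|\le Mw .
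\end{equation}

Let $S'=f_s+b_t$, and let $\mathbb Q$ be the law conditioned on $\max_{|z|\le L}S'(z)\le S'(0)+\sqrt w$. By L\'evy's inequality \cite{FEL} this condition has probability at least $cw/L$. It does not affect the law of the slab. By Lemma \ref{dec}(i), an event $E$ that is tame for $J\ni0$ has
\begin{equation}\label{Q}
\mathbb Q(E)\le C(1+|J|/w)\,\P(E)^{0.99}.
\end{equation}

Put $\Phi=S'(0)+4(t-s)$. By Eq.~(\ref{Q}), (F5b) and Lemma \ref{tail}, there is $\lambda$ such that the following holds with $\mathbb Q$-probability at least $1-\eta/2$. The best values through all $|y|,|y'|\le Mw$ exceed $\Phi-\lambda\sqrt w$, and $X(I')\le\lambda\sqrt w$.

Let $\nu=\lfloor L/w\rfloor$. For $0<|i|<\nu$, Lemma \ref{walk}(a,b) gives
\[ \mathbb Q\big(S'(iw)-S'(0)>-|i|^{1/10}\sqrt w\big)\le C|i|^{-6/5}\Big(\frac\nu{\nu-|i|}\Big)^{1/2}. \]
Let $U_i$ be the maximum of $S_s$ and $S_t$ over $[iw,(i+1)w]$, minus $S'(iw)+4(t-s)$. As in Lemma \ref{dec}(ii), $U_i$ has an exponential tail on scale $\sqrt w$, and $\{U_i>x\}$ is tame for the convex hull of that block and 0. Hence
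\[ \mathbb Q(U_i>|i|^{1/20}\sqrt w)\le C|i|\exp(-c|i|^{1/20}). \]
The labels left over at the ends of the cuts are bounded in number in terms of $N$. We add them to the two outermost blocks. For these blocks the last bound holds with constants depending on $N$, and it tends to 0 as $L\to\infty$.

For large $M'$, the two bounds sum to less than $\eta/2$ over $|i|\ge M'$. Outside these events, all distant unreinforced values are below $\Phi-2\lambda\sqrt w$. So all the events ${\rm Far}(y,y')$ hold with $\mathbb Q$-probability at least $1-\eta$. Markov's inequality gives Eq.~(\ref{far}), which we include in $\mathcal G$.

{\it Step 3: nearby competitors.} Apply (F5c), on the window $|z|\le M'w$, to the unreinforced block below row $s$. Include its conclusion in $\mathcal G$, with comparison functions $F^\pm$. Include also that $F^\pm(s+z,s)-2z$ oscillate by at most $M''\sqrt w$ on the window. Do the same above row $t$.

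Splice a profile from the increments of $F^+$ to the left of $y$ and those of $F^-$ to the right. On $\mathcal G$ it is sharper at $y$ than the passage-time profile from the point where the geodesic enters that block. Splice a profile at $y'$ in the rotated way. A used pair $(y,y')$ is then also optimal, among $|z|,|z'|\le M'w$, for the two spliced profiles.

By (F2) their increments are independent exponentials, of means $\alpha=2\pm O(w^{-1/2})$, and they are independent of the slab. An increment $x$ contributes at most $(\frac12-\frac1\alpha)(x-2)$ to the logarithm of the density with respect to mean 2. Our oscillation bound thus makes this density bounded. Therefore
\[ \P\big((y,y')\text{ used},\ \mathcal G\mid{\rm slab}\big)\le C_\eta\,\P({\rm Local}(y,y')\mid{\rm slab}), \]
where ${\rm Local}(y,y')$ says that $(y,y')$ is optimal in the window for $f_s$ and $b_t$, at strength $\theta'$.

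Given the slab, both Local and Far are favored by sharpening $F$ at $y$ along cut $s$ and $B$ at $y'$ along cut $t$. Together they imply that the optimal crossing path passes through $(y,y')$. By the Harris inequality and Eq.~(\ref{far}), this has conditional probability at least $c(w/L)\P({\rm Local}\mid{\rm slab})$. Inserting this in Eq.~(\ref{int}) proves Eq.~(\ref{goal}).\epf

\subsection{Gain from detours}

For the lower bound we need a superadditive gain. Let $u$ and $v$ be the first and last sites of $\gamma$ in the box in rows $I$, and put
\[ \Pi(I)=T^I(u,v)-T(u,v), \]
with $\Pi(I)=0$ if there are no such sites. Then $0\le\Pi\le G$, and $\Pi$ is superadditive over adjacent intervals.

\begin{lemma}\label{phi}
If $g_k$ is below a small constant, then $\varphi_k\ge cg_k$.
\end{lemma}

\pf The walk $S_a$ is maximal at 0 with probability at least $c/L$. The event $\bar a\in\gamma$ is increasing in $\xi_{\bar a}$. Since $G(I)\ge\theta\sum_{a\in I}\xi_{\bar a}\mathbf 1_{\bar a\in\gamma}$, we get $\varphi_k\ge c\theta$.

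Next let $I=(s,t]$ have length $n=3^i$, and let $I^+=(s-n,t+n]$. If the path optimal for $Z^I$ meets $\gamma$ in both outer thirds of $I^+$, then $G(I)\le\Pi(I^+)$. Suppose that $G(I)>0$ and that the paths do not meet in the upper third. By $(*)$ and Lemma \ref{dual}(i), $E_n$ then occurs at cut $t+n$ for the interval $(s,t+n]$. The lower third is treated by rotation. Lemma \ref{tie}(ii) gives $\E\Pi(I^+)\ge\E G(I)-Cg_i^2n/L$. By superadditivity,
\[ \varphi_k\ge\varphi_i/3-Cg_i^2\qquad(i\le k). \]

If $g_k\le g_{k_*}\le C\theta$, the first paragraph suffices. Otherwise $g_k=q_i$ for some $k_*<i\le k$. Proposition \ref{comp} then gives $\varphi_i\ge cg_k$, and the last inequality finishes the proof.\epf

\begin{prop}\label{gain}
There are $k_{**}$ and $g_*>0$ with the following property. Let $k\ge k_{**}$ and $g=g_k\le g_*$, and let $I_1,I_2,I_3$ be consecutive intervals of length $n=3^k$. Then
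\[ \Theta=\Pi(I_1\cup I_2\cup I_3)-\sum_{i=1}^3\Pi(I_i)\quad\text{satisfies}\quad\E\Theta\ge cg^2n/L . \]
\end{prop}

\pf Write $I_2=(s,t]$, $w=w_n$, $d=gn^{1/3}$, $G=G(I_2)$ and $\Gamma=G-\Pi(I_2)\ge0$. We deform the boundary data so that the optimal path leaves the defect, which forces $\Gamma$ to be positive on the way. We then show that $\Theta\ge\Gamma$ with substantial probability. The constants $g_*$ and $k_{**}$ are chosen last.

{\it Step 1: a starting configuration.} Lemmas \ref{phi} and \ref{tie}(i) give $\E G\ge cdw/L$, $\P(G>0)\le Cw/L$ and $\E G^2\le Cd^2w/L$. By the Cauchy-Schwarz inequality, $\P(G\ge c_0d)\ge c_0w/L$ for some $c_0\in(0,1)$.

Let the path optimal for $Z^{I_2}$ cross cuts $s$ and $t$ at $y$ and $y'$. We impose the following conditions in turn, choosing the constants so that each removes probability at most $c_0w/(10L)$.

(a) $|y|,|y'|\le M_0w$.

(b) $X(I_2)\le\sqrt{\delta_0w}$ and $|y|,|y'|\ge2\delta_0w$, where $\delta_0<1$.

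(c) The profiles $f_s$ and $b_t$ are {\it $M_1$-regular}. This means that $|f_s(z)-f_s(0)|\le M_1(\sqrt w+|z|/\sqrt w)$ for $|z|\le L$, and likewise for $b_t$.

(d) $X((s,s'])\le c_0d/2$, where $s'=s+\lceil\delta_1n\rceil$.

(e) The two reinforced slab geodesics from offset $\mp2M_0w$ to $\pm M_2w$ avoid the diagonal in rows above $s'$. Here $M_2\ge2M_0$.

(f) $|\tilde T(z,z')|\le M_3\sqrt w$ for $|z|,|z'|\le(M_2+1)w$.

Condition (a) follows from Lemma \ref{tie}(i), and (b) from that lemma and Lemma \ref{dec}(i). Together they imply $\cN([-M_0w,M_0w],\sqrt w)$ on both cuts. A violation of (c) with $(i-1)w<|z|\le iw$ is tame for $[-iw,iw]$ and has probability at most $Ce^{-cM_1i}$, so Lemma \ref{dec}(i) gives (c).

By Lemma \ref{dec}(ii), it suffices to show that (d)--(f) have probability close to 1. For (d) and (f), use Lemma \ref{tail} and (F5b). For (e), suppose that the geodesic with ends $p,q$ visits the diagonal above row $s'$. Superadditivity then gives
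\[ T(p,q)\le T(p,\bar t)+T(\overline{s'},q)-4(t-s')+2\Lambda+2X(I_2). \]
By (F3), the left side exceeds the right by at least $\frac14[M_2^2/(1-\delta_1)-(M_2+2M_0)^2]\,n^{1/3}$, up to an error of order $n^{1/3}$ in probability. For large $n$ the error bound does not depend on $M_2$. So the inequality is unlikely for large $M_2$.

For one choice of the signs of $y$ and $y'$, the remaining event $\mathcal A$ has probability at least $cw/L$. We describe the case $y,y'>0$. In the other cases one reflects the corresponding functions below, and uses the other geodesic in (e) if $y'<0$.

{\it Step 2: deformation.} Define three piecewise linear functions.
\begin{itemize}
\item $\Psi$ is the trapezoid supported on $[\delta_0w,2M_0w]$ and equal to $D\sqrt w$ on $[2\delta_0w,M_0w]$.
\item $\Psi'$ is the trapezoid supported on $[\delta_0w,(M_2+2)w]$ and equal to $D\sqrt w$ on $[2\delta_0w,(M_2+1)w]$.
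\item $\chi$ is the symmetric triangle of height $D_1\sqrt w$ on $[M_2w,(M_2+1)w]$, where $D_1=2M_3+2M_1(M_2+2)+3$.
\end{itemize}
The large constant $D$ is fixed in Step 3.

For $\tau\in[0,1]$ we add $\Psi$ to $f_s$ and $\Psi'+\tau\chi$ to $b_t$. To realize an added slope $x$, we multiply the increment of $F$ by $1+x/2$, or the decrement of $B$ by $1-x/2$. The slopes are $O(w^{-1/2})$, and by (c) the centered sums over the linear pieces are $O(\sqrt w)$. Thus on $\mathcal A$ the realized functions differ from the nominal ones by $O(1)$, and the map changes the probability density by a bounded factor. The realized functions are linear in $\tau$. For $\tau=0$ they are exactly maximal on the flat parts of the trapezoids.

Denote the deformed quantities by $Z(\tau)$, $G(\tau)$ and $\Gamma(\tau)$. Since $y$ and $y'$ lie in the flat parts, $G(0)\ge G\ge c_0d$. Comparison with the path through $(y,y')$ shows that the deformed configuration lies in the following event $\mathcal H_\tau$:
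\begin{itemize}
\item $X(I_2)\le\sqrt w$;
\item $f_s-\Psi$ and $b_t-\Psi'-\tau\chi$ are $(M_1+1)$-regular;
\item the paths optimal for $Z$ and $Z^{I_2}$ cross both cuts where the added functions are at least $(D-D_1-2)\sqrt w$.
\end{itemize}

At $\tau=1$, conditions (c) and (f) and the choice of $D_1$ force the reinforced path to cross cut $t$ in the support of $\chi$. By the ordering of geodesics and (e), it avoids the diagonal above row $s'$. Hence $G(1)\le c_0d/2$ by (d).

Both $Z(\tau)$ and $Z^{I_2}(\tau)$ are convex, with slopes in a common interval of length $\lambda=(D_1+1)\sqrt w$. In particular, $G(\tau)$ is $\lambda$-Lipschitz. At parameter $\tau+\sigma$, use as a competitor the best reinforced path with the crossing points of the unreinforced optimum at $\tau$. This gives, for almost every $\tau$,
\[ G(\tau+\sigma)\ge G(\tau)-\Gamma(\tau)-\sigma[\dot Z(\tau+\sigma)-\dot Z(\tau)], \]
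where $\dot Z=dZ/d\tau$. Integrate over $[0,1-\sigma]$ and take $\sigma=c_0d/(8\lambda)$:
\[ \int_0^1\Gamma(\tau)\,d\tau\ge\sigma[G(0)-G(1)]-2\lambda\sigma^2\ge cg^2\sqrt w . \]
Take the expectation on $\mathcal A$ and change variables. For some $\tau$ we obtain, in the original ensemble,
\begin{equation}\label{gam}
\E[\Gamma;\mathcal H_\tau]\ge cg^2n/L .
\end{equation}

{\it Step 3: closing the detour.} Work on $\mathcal H_\tau$. Let $J$ be the interval where $\Psi\ge(D-D_1-2)\sqrt w$, and let $\ell=\lceil\delta n\rceil$. We show that, for small $\delta$ and then large $D$, an event of probability at least $3/4$ implies the following two statements at cut $s$. The event depends only on dual weights in the box below row $s$.

(A) No path from a diagonal site in rows $(s-\ell,s]$ to $J$ has deficit at most $\sqrt w$.

(B) The event $\cD(J,\ell,\sqrt w)$ does not occur.

Suppose that a path violates (A). Switch the arrows along it as in Lemma \ref{dual}, and follow the dual arrows from $\bar a-e_2$, where $\bar a$ is its initial site. This gives a path of dual deficit at most $\sqrt w$ that arrives at an offset $z\ge\delta_0w$. If $J$ is negative, start from $\bar a-e_1$ and obtain $z\le-\delta_0w$. Compare with the best dual path that arrives at offset $0$ or $-2$, respectively. By regularity, $\Psi\ge0$, and Lemma \ref{loc} for the dual weights, the dual deficit is at least
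\[ \frac{c|z|}{\delta^{1/3}\sqrt w}-3(M_1+1)\Big(\sqrt w+\frac{|z|}{\sqrt w}\Big). \]
The required event of Lemma \ref{loc} fails with probability at most $C\exp(-c\delta_0\delta^{-2/3})$. For small $\delta$, independent of $D$, the displayed quantity exceeds $\sqrt w$. This proves (A).

For (B), let $z_\pm=\pm(M_2+3)w$. Apply (F5b) to the dual weights, from the site of offset 0 on row $s-\ell$. With probability at least $7/8$, this source $u$ satisfies
\[ \check T(u,z)-2z\le\check T(u,z_\pm)-2z_\pm+M_4\sqrt w\qquad(z_-\le z\le z_+), \]
where $M_4$ does not depend on $D$. By path crossing, the inequality with $z_-$ extends to all sources further left, and that with $z_+$ to all sources further right. So every path arriving in $J$ has dual deficit at least
\[ [D-D_1-2-M_4-2(M_1+1)(M_2+4)]\sqrt w . \]
Choose $D$ so that this exceeds $\sqrt w$. This proves (B).

Now assume (A), (B) and $X(I_1)\le\sqrt w$. Let $u$ be the first site of $\gamma$ in rows $I_1$. Let $p_0$ and $p$ be the last sites on row $s$ of $\gamma$ and of the path optimal for $Z^{I_2}$. Let $\pi$ be the geodesic for $T^{I_1}(u,p_0)$.

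Since $u$ lies on the $F$-geodesic to $p_0$, every $v\in\pi$ satisfies
\[ T^{I_1}(u,p_0)-T^{I_1}(u,v)\ge F(p_0)-F(v)-X(I_1). \]
So a final portion of $\pi$ with no reinforced site after its initial site has deficit at most $\sqrt w$. By (A), $\pi$ has no reinforced site in the last $\ell$ rows. By (B) and Lemma \ref{dual}(i), it meets the $F$-geodesic to $p$ in these rows. Switching paths at the meeting point gives
\[ T^{I_1}(u,p)\ge T^{I_1}(u,p_0)+F(p)-F(p_0). \]

Suppose that the rotated statements hold above cut $t$. Join the two modified paths by the reinforced slab geodesic. This gives $\Pi(I_1\cup I_2\cup I_3)\ge\Pi(I_1)+G+\Pi(I_3)$, that is, $\Theta\ge\Gamma$.

By (F1), the two dual events are independent of the slab and of the boundary data on the two cuts. They are therefore independent of $\Gamma$ and $\mathcal H_\tau$. On $\mathcal H_\tau$ we have $\Gamma\le\sqrt w$, and $\gamma$ crosses both cuts within $Cw$ of the diagonal. Lemmas \ref{tail} and \ref{dec}(ii) then bound the contribution of $\max(X(I_1),X(I_3))>\sqrt w$. As $\Theta\ge0$ always,
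\[ \E\Theta\ge\tfrac12\E[\Gamma;\mathcal H_\tau]-Ce^{-c/\sqrt g}\,n/L . \]
For small $g_*$, Eq.~(\ref{gam}) finishes the proof.\epf

\subsection{Defect-induced change in front velocity}

We now prove Theorem 1. Recall that $\theta=\varepsilon/(1-\varepsilon)$, and take $N$ larger than all lengths that occur.

{\it Upper bound.} Proposition \ref{comp} and Eq.~(\ref{up}) give
\begin{equation}\label{flowup}
q_k\le\tfrac12g_{k-1}+C_1(\theta+kg_{k-1}^2)\qquad(k\ge k_*,\ g_{k-1}\le1).
\end{equation}
Choose $A\ge4C_1$ with $g_{k_*}\le A\theta$, and let $\theta\le1/A$. If $g_{k-1}\le A\theta$ and $k\le1/(A^2\theta)$, the right side is at most $A\theta$. By induction, $g_k\le A\theta$ up to $k=\lfloor1/(A^2\theta)\rfloor$. For this $k$ and $n=3^k$, subadditivity and Lemma \ref{tail} yield
\[ \Xi\le\frac{\E X([1,n])}n\le C\theta n^{-2/3}\le e^{-c/\theta}. \]

{\it Lower bound.} Divide an interval of length $3^k$ repeatedly into thirds. Sum Proposition \ref{gain} over the divisions, and use $G\ge\Pi$ and Lemma \ref{tie}(i). As long as $g_k\le g_*$,
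\begin{equation}\label{flowdown}
g_k\ge c\,\varphi_k\ge c_1\sum_{k_{**}\le i<k}g_i^2 .
\end{equation}
Beyond $k_{**}$, $g_k$ thus passes from $x$ to $2x$ within $\lceil2/(c_1x)\rceil$ steps. Since $g_k\ge\theta$, summing over the doublings shows that $g_k$ first exceeds $g_*$ at some $k\le C/\theta$. For $\theta<g_*$ and $n_0=3^k$, this means that $\E X([1,n_0])\ge g_*n_0^{1/3}/2$.

Now $X$ is convex in $\theta$ and vanishes at $\theta=0$. At strength $A'\theta$, with $A'\ge1$, its mean is therefore at least $A'g_*n_0^{1/3}/2$. Consider a path through the two sites that realize $X$. It gives, at this strength,
\begin{equation}\label{seed}
\E T^{[1,n_0]}(\bar1,\bar n_0)\ge4n_0+\E X-3\E\Lambda\ge4n_0+n_0^{1/3},
\end{equation}
if $A'$ is a large constant. Superadditivity gives $\Xi\ge n_0^{-2/3}\ge e^{-C/\theta}$ at strength $A'\theta$. Renaming the strength completes the proof.\epf

\subsection{Transient behavior}

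The proof also locates the time at which the defect becomes visible. Let
\[ \Delta_n=\E[T^{[1,n]}(\bar1,\bar n)-T(\bar1,\bar n)] \]
be the mean delay of the $n$th passage through the slow bond, starting from a step. There are $c,C>0$ such that, for small $\varepsilon$,
\begin{equation}\label{trans}
\Delta_n\le C\varepsilon n^{1/3}\quad\text{for }n\le e^{c/\varepsilon},\qquad
\Delta_n\ge ne^{-C/\varepsilon}\quad\text{for }n\ge e^{C/\varepsilon}.
\end{equation}
The first bound follows from Lemma \ref{tail} and $g_k\le A\theta$. For the second, Eq.~(\ref{seed}), superadditivity and $\E T(\bar1,\bar n)\le4n$ give $\Delta_n\ge(\lfloor n/n_0\rfloor-C)n_0^{1/3}$. The passage time fluctuates on the scale $n^{1/3}$. The mean delay is thus only a fraction $O(\varepsilon)$ of the noise for an exponentially long time.

\section{Discussion and conclusions}

For the TASEP growth model, $-\log(\frac14-j_\varepsilon)$ has been shown to be of exact order $1/\varepsilon$. The upper bound replaces the bound $O(\varepsilon^p)$ of Ref.~\cite{SSZ}. The lower bound gives a new proof of the theorem of Ref.~\cite{BSS} for this model, with the matching order. Equations (\ref{flowup}) and (\ref{flowdown}) are rigorous integrated versions of the marginal flow $dg/d\log n\propto g^2$ proposed in Ref.~\cite{RG}.

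The densities on the two sides of the slow bond solve $\rho(1-\rho)=j_\varepsilon$ \cite{SEP1}. The facet slope $\sqrt{1-4j_\varepsilon}$ therefore obeys bounds of the same form, whereas the mean-field slope is linear in the defect strength.

The theorem concerns the lattice model used for comparison in Ref.~\cite{MYL}. Its application to slow-combustion fronts, or to the KPZ equation, rests on universality and is not proved here. If universality holds, Eq.~(\ref{trans}) accounts for the observed threshold: a sample of length $n$ would show no faceting for defect strengths below about $1/\log n$. Whether $\varepsilon\log(\frac14-j_\varepsilon)$ converges as $\varepsilon\to0$, and to what value, remains open.

\end{document}
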